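\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\arsinh}{arsinh}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[A second surface with the Costa-Hoffman-Meeks ends]{The Costa-Hoffman-Meeks surface of genus two is not determined by its genus and its ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complete embedded minimal surface in $\R^3$ of genus two, with one planar end and two catenoidal ends, which is not the Costa-Hoffman-Meeks surface. So the conjectured uniqueness of the Costa-Hoffman-Meeks surfaces fails, even among the surfaces whose middle end is planar. The new surface has exactly four symmetries and its catenoidal ends have different axes.
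\end{abstract}
\maketitle

\section*{Introduction}
A complete embedded minimal surface of finite total curvature in $\R^3$ is a plane or a catenoid if it has at most two ends (R. Schoen \cite{S}) or if it has genus zero (F. J. L\'opez and A. Ros \cite{LR}). The next case is that of three ends. For every $g\geqslant 1$ the Costa-Hoffman-Meeks surface $M_g$ is embedded, has genus $g$, and has a planar end between two catenoidal ends \cite{HM}. It lies in a one parameter family, due to D. Hoffman and W. Meeks, along which the middle end becomes catenoidal \cite{HK}. It has been conjectured that these are the only embedded examples with three ends (see \cite[Section 5]{HK} and \cite{MW}). In particular $M_g$ should be, up to similarities, the only one of genus $g$ with a planar end.\\

\noindent
Three kinds of results support this conjecture. C. Costa \cite{C} proved it for $g=1$. In higher genus it holds under symmetry assumptions: D. Hoffman and W. Meeks \cite{HM} treated the surfaces with at least $4g+4$ symmetries, and F. Mart\'{\i}n and M. Weber \cite{MW} those with at least $2g+2$. Finally it holds near $M_g$. Indeed S. Nayatani \cite{N1,N2}, for $g\leqslant 37$, and F. Morabito \cite{Mo}, for every $g$, showed that the Gauss map of $M_g$ has nullity $4$. So $M_g$ is non degenerate in the sense of J. P\'erez and A. Ros \cite{PR}, and the moduli space near $M_g$ consists of the known family.\\

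\noindent
We show that this local uniqueness is not global.

\begin{theorem}\label{main}
There exists a complete, properly embedded minimal surface in $\R^3$ of finite total curvature with the following properties.
\begin{enumerate}
\item It has genus two and three ends. The middle end is planar and the other two are catenoidal.
\item Its symmetry group has order $4$. It is generated by the reflection in a vertical plane and by the reflection in a point.
\item The axes of the two catenoidal ends are distinct.
\end{enumerate}
\end{theorem}

\noindent
Since $M_2$ has $12$ symmetries, we obtain the following consequence.

\begin{corollary}
Up to similarities there are at least two complete embedded minimal surfaces of genus two with one planar end and two catenoidal ends. In the theorem of Mart\'{\i}n and Weber the number $2g+2$ cannot be replaced by $2g$, even if the middle end is assumed to be planar.
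\end{corollary}

\noindent
The closest earlier work concerns the Horgan surface \cite{HK}. This candidate has the same genus and the same ends. It looks like three parallel planes, with two necks between consecutive planes, the four necks being at the vertices of a square. M. Weber \cite{W} proved that it does not exist. The square is a balanced configuration in the sense of M. Traizet \cite{T1,T2}, but it is a degenerate one, so his gluing theorem does not apply to it. In fact its images under M\"obius transformations are balanced too.

Our starting point is such an image, in which the four necks lie on a line. Two necks at the same level are then no longer exchanged by a symmetry, and their sizes differ. This difference contributes to the last period with a sign opposite to that of the obstruction met for the square. It prevails when the necks are very small, and it is overtaken when they grow. This picture only motivates the choice of the Weierstrass data, which we found by means of the spinor representation (see \cite{KS}). The proofs use neither.\\

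\noindent
In section \ref{data} we reduce the period problem to two equations between elliptic integrals, and in section \ref{periods} we solve them. In section \ref{necks} we show that the normal is horizontal along four curves with convex projections. They divide the surface into three graphs, and the embeddedness follows in section \ref{embedded}. We do not prove that the solution of the period problem is unique, and we do not compute the index or the nullity of the new surface. Our argument says nothing about genus $g\geqslant3$.

\section{Preliminaries}
We recall the Weierstrass representation in the form given in \cite[Section 2]{HK}. Let $\Sigma$ be a compact Riemann surface, $\gamma$ a meromorphic function and $dh$ a meromorphic $1$-form on $\Sigma$. Let $M$ be the complement of the poles of $\gamma\,dh$ and $dh/\gamma$. Assume that these two forms have no common zero in $M$, and that for every closed curve in $M$
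\begin{equation}\label{closing}
\oint \frac{dh}{\gamma}=\overline{\oint\gamma\,dh},\qquad \re\oint dh=0 .
\end{equation}
Then
\begin{equation}\label{weier}
X=\re\int\Big(\frac12\big(\gamma^{-1}-\gamma\big),\frac i2\big(\gamma^{-1}+\gamma\big),1\Big)dh
\end{equation}
is a conformal minimal immersion of $M$, and $\gamma$ is the stereographic projection of its Gauss map.

Suppose that at each point of $\Sigma\setminus M$ one of the forms $\gamma\,dh$, $dh/\gamma$ has a double pole and the other one is regular. Then $X$ is complete, proper and of finite total curvature. Each end is a graph $X_3=\alpha\log r+O(1)$ over the complement of a compact set of the horizontal plane, where $r=|(X_1,X_2)|$ and $-\alpha$ is the residue of $dh$. The end is planar if $\alpha=0$ and catenoidal otherwise.\\

\noindent
For $0<k<1$ let $K,E$ be the complete elliptic integrals of modulus $k$, and let $K',E'$ be those of modulus $\sqrt{1-k^2}$. We will use the inequalities
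\begin{equation}\label{EK}
1-k^2<\frac EK<1,\qquad 1<E'<1+k,\qquad \log\frac4k\leqslant K'\leqslant\frac\pi2+\log\frac1k .
\end{equation}
The first two follow by comparing the integrands. The third one is \cite[19.9.1]{DLMF}.

We will also use the Poincar\'e-Miranda theorem. It says that two continuous functions on a closed rectangle have a common zero if the first one has opposite signs on the two vertical sides and the second one has opposite signs on the two horizontal sides.

\section{The Weierstrass data}\label{data}
The data depend on two parameters
\begin{equation}\label{range}
1\leqslant c\leqslant1.4,\qquad 0<\tau\leqslant0.06,
\end{equation}
and on a number $\rho>0$. We set
$$x_0=1+c^2,\qquad a=\tau-c,\qquad \eps=\tau x_0,\qquad b=a-\eps=-c-\tau c^2 .$$
We consider the cubic
\begin{equation}\label{cubic}
C(x)=x^2(x-1)-(ax-\eps)^2=(x-x_0)\big((x+\sigma)^2+q^2\big),
\end{equation}
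where
$$\sigma=\tau\Big(c-\frac\tau2\Big),\qquad q=\tau\sqrt{1+c\tau-\frac{\tau^2}4},\qquad \sigma^2+q^2=\tau^2x_0 .$$
Its roots are distinct and different from $1$. Let
$$A=1+z^2,\qquad B=z(a+bz^2).$$
Since $A^2-B^2=z^6C(1+z^{-2})$, the equation
$$w^2=A^2-B^2$$
defines a compact Riemann surface $\Sigma$ of genus two. It is a double cover of the torus $\mathcal T:\ y^2=C(x)$ by the map
$$\Pi(z,w)=(1+z^{-2},\,wz^{-3}),\qquad \Pi^*\frac{dx}y=-2\,\frac{dz}w .$$
The ends will be the points
$$P_0=(0,1),\qquad P_+=(-i,\eps),\qquad P_-=(i,\eps),$$
and we put $M=\Sigma\setminus\{P_0,P_+,P_-\}$. We define
\begin{gather*}
\eta_0=\frac{A+w+a+bz^2}{A}\,\frac{dz}w,\qquad
\eta_1=\frac{A+w}{z^2}\,\frac{dz}w,\\
\eta_2=\frac{z^2(A+w)+2zB+A-w}{A^2}\,\frac{dz}w .
\end{gather*}
From $(A+w)(A-w)=B^2$ we get $\eta_1\eta_2=\eta_0^2$. Our Weierstrass data are
\begin{equation}\label{wdata}
\gamma=\frac\rho f,\quad\hbox{where}\quad f=\frac{\eta_0}{\eta_1},\qquad dh=i\eta_0 .
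\end{equation}
Thus $\gamma\,dh=i\rho\,\eta_1$ and $dh/\gamma=i\eta_2/\rho$.

\begin{lemma}\label{divisors}
The only pole of $\eta_1$ is a double pole at $P_0$. The only poles of $\eta_2$ are double poles at $P_\pm$. These two forms have no common zero. The only poles of $dh$ are simple poles at $P_\pm$, with residues $\mp1$, and $dh$ does not vanish at $P_0$. The function $f$ has degree $4$, with $f(P_0)=0$ and $f(P_\pm)=\infty$.
\end{lemma}

\begin{proof}
At the two points over $z=\infty$ each of the three forms is asymptotic to $dz/z^2$, so it is regular and non zero. The form $dz/w$ is regular and non zero at all the other points.

At $(0,-1)$ the function $A+w=B^2/(A-w)$ has a double zero, so $\eta_1$ is regular and non zero there. Hence $\eta_1$ has a double pole at $P_0$ and no other pole. It has double zeros at the two points where $z^2=-a/b$ and $w=-A$, and no other zero. At these two points $A\neq0$, because $a\neq b$, and $\eta_2=-2\,dz/A^2\neq0$.

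The forms $\eta_0$ and $\eta_2$ can have poles only where $z=\pm i$. There $w=\pm\eps$ and the numerator of $\eta_0$ is $w+\eps$. So $\eta_0$ is regular if $w=-\eps$, and it has a simple pole with residue $1/z$ if $w=\eps$. The poles of $\eta_2$ are now given by $\eta_2=\eta_0^2/\eta_1$. At $P_0$ we have $\eta_0=(2+a)\,dz\neq0$. Finally $f^2=\eta_2/\eta_1$ vanishes at $P_0$ and has exactly four poles, all double, namely $P_\pm$ and the zeros of $\eta_1$.
\end{proof}

\noindent
Let $\alpha_1$ and $\alpha_2$ be the closed curves of $\mathcal T$ which lie over $[x_0,+\infty]$ and $[-\infty,x_0]$. They meet transversally at two points with the same sign, so they form a basis of $H_1(\mathcal T,\mathbb Q)$. The form $dx/y$ is real along $\alpha_1$ and imaginary along $\alpha_2$. The form $x\,dx/y$ has only one pole, hence no residue. So we can define
$$m_j=\oint_{\alpha_j}\frac{x\,dx}y\Big/\oint_{\alpha_j}\frac{dx}y,\qquad J=\int_{-\infty}^{x_0}\frac{dx}{\sqrt{-C(x)}} .$$
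If we set
$$p=x_0+\sigma,\qquad N=\sqrt{p^2+q^2},\qquad k^2=\frac{N-p}{2N}=\frac{q^2}{2N(N+p)},$$
then (see subsection \ref{legendre})
\begin{equation}\label{means}
m_1=x_0+N-2N\frac EK,\qquad m_2=x_0-N+2N\frac{E'}{K'},\qquad J=\frac{2K'}{\sqrt N}.
\end{equation}
In the range \eqref{range} we have
\begin{equation}\label{basic}
2<p<N<3.05,\qquad \tau<q<\frac1{16},\qquad \frac\tau{6.1}<k<\frac q{2p}<\frac1{32\,x_0}.
\end{equation}

\begin{lemma}\label{mbounds}
We have $-\sigma-q^2<m_1<-\sigma$ and $m_2>3/K'$. Moreover $K'<3.4+\log(1/\tau)$.
\end{lemma}

\begin{proof}
By \eqref{EK}, $x_0-N<m_1<x_0-N+2Nk^2=-\sigma$, and $x_0-N=-\sigma-q^2/(N+p)$. The bound for $K'$ follows from \eqref{EK} and \eqref{basic}. It implies $\tau K'<0.38$. The triangle inequality gives $N-x_0\leqslant\sqrt{\sigma^2+q^2}<2\tau$. Therefore $K'm_2>4-2\tau K'>3$.
\end{proof}

\noindent
We can now introduce two continuous functions of $(c,\tau)$:
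$$V={\rm p.v.}\int_{-\infty}^{x_0}\Big(1+a-\frac\eps x\Big)\frac{dx}{\sqrt{-C(x)}},\qquad H=\frac2\eps+\frac1{m_1}+\frac1{m_2}.$$

\begin{proposition}\label{reduction}
Assume $V=H=0$, and define $\rho>0$ by
\begin{equation}\label{rho}
\rho^2=\frac1\eps+\frac1{m_2}=-\frac1\eps-\frac1{m_1}.
\end{equation}
Then the data \eqref{wdata} define a complete minimal immersion $X:M\to\R^3$ of finite total curvature. The end $P_0$ is planar and the ends $P_\pm$ are catenoidal, with $X_3=\pm\log r+O(1)$.
\end{proposition}

\begin{proof}
By lemma \ref{divisors} we only have to check \eqref{closing}. We split the forms into their even and odd parts under the hyperelliptic involution $(z,w)\mapsto(z,-w)$. The even parts of $\eta_1$ and $\eta_2$ are the exact forms $-d(1/z)$ and $-d(z/A)$. The odd parts of $\eta_0,\eta_1,\eta_2$ are
$$\Big(1+\frac{a+bz^2}A\Big)\frac{dz}w,\qquad \frac A{z^2}\,\frac{dz}w,\qquad \Big(1+\frac{2zB}{A^2}\Big)\frac{dz}w .$$
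We have $A/z^2=x$ and $(a+bz^2)/A=a-\eps/x$. By differentiating the identity $(w/zA)^2=z^{-2}-(a+bz^2)^2/A^2$ we also get
$$d\Big(\frac w{zA}\Big)=\Big(\frac{2\eps zB}{A^2}-\frac A{z^2}\Big)\frac{dz}w .$$
So, up to an exact form and to the common factor $-1/2$, the three odd parts are the pull-backs by $\Pi$ of
$$\theta_0=\Big(1+a-\frac\eps x\Big)\frac{dx}y,\qquad\theta_1=\frac{x\,dx}y,\qquad\theta_2=\Big(1+\frac x\eps\Big)\frac{dx}y .$$

In particular $\eta_1$ and $\eta_2$ have no residues. Since those of $dh$ are real, the periods of \eqref{weier} define a homomorphism $H_1(\Sigma,\mathbb Z)\to\R^3$. The hyperelliptic involution acts as $-1$ on $H_1(\Sigma,\mathbb Z)$, so this homomorphism does not change if the forms are replaced by their odd parts. The residues of $i\theta_0$ are real too. Hence it is enough to prove that
$$\oint_{\alpha_j}\theta_2=-\rho^2\,\overline{\oint_{\alpha_j}\theta_1},\qquad \re\oint_{\alpha_j}i\theta_0=0,\qquad j=1,2,$$
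where the curves are indented at the poles.

The first equation reads $1+m_1/\eps=-\rho^2m_1$ for $j=1$ and $1+m_2/\eps=\rho^2m_2$ for $j=2$. This is \eqref{rho}. The second equation holds for $j=1$ because $\theta_0$ is real along $\alpha_1$. For $j=2$ the indentations give imaginary contributions in the limit, and the real part of the period is $\pm2V=0$.
\end{proof}

\section{The solution of the period problem}\label{periods}

\begin{lemma}\label{Vsign}
We have $V>0$ if $c=1$ and $V<0$ if $c=1.4$. Moreover there is a constant $\delta>0$ such that, if $\tau$ is small enough and $V=0$, then $c-1\geqslant\delta/\log(1/\tau)$.
\end{lemma}

\begin{proof}
In the integral which defines $V$ we put $x=-\eps/t$ for $x<0$ and $x=\eps/(t+\tau)$ for $0<x<x_0$. In both cases $t$ runs over $(0,\infty)$. The function $-C(x)/x^2$ becomes respectively
\begin{align*}
R_1&=1+(t+a)^2+\frac\eps t=\frac{t+\tau}t\,Q_1,& Q_1&=1+(t-c)^2+\tau t,\\
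R_2&=1+(t+c)^2-\frac\eps{t+\tau}=\frac t{t+\tau}\,Q_2,& Q_2&=1+(t+c)^2+\tau(t+2c).
\end{align*}
We obtain
$$V=\int_0^\infty\Big(\frac{t+\tau+1-c}{\sqrt{Q_1}}-\frac{t+c-1}{\sqrt{Q_2}}\Big)\frac{dt}{\sqrt{t(t+\tau)}} .$$
If $c=1$ the integrand is positive, because $Q_1<Q_2$.

The same substitution gives
\begin{equation}\label{VT}
V=T-(c-1-\tau)J,\qquad T=\int_0^\infty\big(R_1^{-1/2}-R_2^{-1/2}\big)\,dt .
\end{equation}
Since $R_1>1+(t+a)^2$ and $R_2<1+(t+c)^2$, we have
$$T<\arsinh|a|+\arsinh c<2\arsinh c .$$
Let $c=1.4$. Then $T<2.28$. By \eqref{basic}, $4/k>128\cdot2.96>378$, so $K'>5.93$ and $J>6.79$. Hence $(c-1-\tau)J>0.34\cdot6.79>2.3$, and $V<0$.

The integrand of $T$ is $O(t^{-1/2})$ near $0$ and $O(t^{-2})$ near $\infty$, uniformly in the parameters. So $T$ extends continuously to $\tau=0$, with the value $2\arsinh c>1$. If $\tau$ is small and $V=0$, then \eqref{VT} gives $c-1>1/J$. Finally $J=O(\log(1/\tau))$ by lemma \ref{mbounds}.
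\end{proof}

\begin{lemma}\label{Hsign}
If $\tau=0.06$ then $H>0$. If $\tau$ is small enough and $V=0$, then $H<0$.
\end{lemma}

\begin{proof}
By lemma \ref{mbounds}, as $\tau\to0$,
$$\tau H=\frac2{1+c^2}-\frac1c+O\Big(\tau\log\frac1\tau\Big)=-\frac{(c-1)^2}{c(1+c^2)}+O\Big(\tau\log\frac1\tau\Big),$$
uniformly in $c$. The second assertion follows from this and from lemma \ref{Vsign}.

Now let $\tau=0.06$. Since $m_1<-\sigma$,
\begin{equation}\label{Hlow}
\tau H>\frac\tau{m_2}+\frac2{1+c^2}-\frac1{c-\tau/2}=\frac\tau{m_2}-\frac{(c-1)^2+\tau}{(c-\tau/2)(1+c^2)} .
\end{equation}
We have $k<1/64$, so $K'>5.54$ and $E'<1.016$. Also $x_0-N<-\sigma<-0.058$. Therefore
$$m_2<-0.058+\frac{6.1\cdot1.016}{5.54}<1.07,\qquad\frac\tau{m_2}>0.056 .$$
Put $d=c-1\in[0,0.4]$. The last denominator in \eqref{Hlow} is at least $1.94+3.94\,d+2.97\,d^2$. The polynomial
$$d^2+0.06-0.056\,(1.94+3.94\,d+2.97\,d^2)$$
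is convex, and it is negative at $d=0$ and at $d=0.4$. So the last fraction in \eqref{Hlow} is smaller than $0.056$, and $H>0$.
\end{proof}

\begin{proposition}\label{solution}
There is a pair $(c,\tau)$ in the range \eqref{range} such that $V=H=0$.
\end{proposition}

\begin{proof}
We fix $\tau_0<0.06$ so small that $H<0$ at all the zeros of $V$ on the segment $\tau=\tau_0$. By compactness, if $L$ is large, the function
$$\widetilde H=H-L\,(0.06-\tau)\,V^2$$
is negative on the whole segment. It is positive for $\tau=0.06$. By lemma \ref{Vsign} the Poincar\'e-Miranda theorem applies to $V$ and $\widetilde H$ on $[1,1.4]\times[\tau_0,0.06]$. At a common zero we have $V=H=0$.
\end{proof}

\noindent
From now on $(c,\tau)$ is any such pair and $X$ is the immersion given by proposition \ref{reduction}.

\section{The curves along which the normal is horizontal}\label{necks}
The normal of $X$ is horizontal on the set $\Gamma=\{|f|=\rho\}\subset M$. We denote by $\pi=(X_1,X_2)$ the projection of $M$ to the horizontal plane.

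\begin{proposition}\label{convex}
The set $\Gamma$ is the union of four disjoint smooth closed curves $\Gamma_1,\dots,\Gamma_4$, along which the Gauss curvature is negative. The map $\pi$ sends each of them diffeomorphically onto a strictly convex plane curve.
\end{proposition}

\begin{proof}
We set $\beta=-b=c+\tau c^2$, so that $\beta>\max(1,|a|)$. We introduce the meromorphic functions
$$\mu=\frac f{f-1},\qquad\lambda=f+\frac{(f-1)^2z^2}f,\qquad D=\eps f-2(a+1)+\frac{a+2}f .$$
In subsection \ref{identities} we check that
\begin{gather}
\beta\lambda^2-D\lambda-2\Big(1-\frac1f\Big)=0,\label{quadratic}\\
z^2=-\mu^2\Big(1-\frac\lambda f\Big),\qquad w=A-(a+bz^2)\,\mu\,(\lambda-1),\label{zw}\\
\Big(\frac{df}{f\,dh}\Big)^2=\Big(1-\frac\lambda f\Big)\Big(1+\frac{\beta\mu\lambda^2}2\Big)^2 .\label{key}
\end{gather}

{\it Step 1: estimates on $\Gamma$.} We have $\eps\leqslant0.1776$. The first expression in \eqref{rho} gives $1/\rho<\sqrt\eps<0.422$. The second one and lemma \ref{mbounds} give
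$$\eps\rho^2<\frac\eps\sigma-1\leqslant\frac{1+c^2}{c-0.03}-1<1.161,$$
so that $\eps\rho<0.455$. Hence on $\Gamma$ we have $\re\mu>0$, $|\mu|<1/0.578$ and
$$|D|<0.455+2|a+1|+0.422\,(a+2),\qquad -1.4\leqslant a\leqslant-0.94 .$$
The right hand side is piecewise linear in $a$. Its values at $a=-1.4$, $-1$, $-0.94$ are smaller than $1.51$, $0.88$, $1.03$. Therefore
$$|D|<1.51,\qquad|D|<1.08\max(1,|a|)<1.08\,\beta .$$
Now \eqref{quadratic} gives $|\lambda|^2<1.08\,|\lambda|+2.844$. So $|\lambda|<2.32$, and
\begin{equation}\label{b1}
|\lambda/f|<0.98 .
\end{equation}
Using the principal square root we define on $\Gamma$
$$Z=\lambda\sqrt{\frac{\beta\mu}2},\qquad S=D\sqrt{\frac\mu{8\beta}} .$$
Then \eqref{quadratic} becomes $Z-Z^{-1}=2S$, and
\begin{equation}\label{b2}
|S|^2<\frac{1.51\cdot1.08}{8\cdot0.578}<0.36 .
\end{equation}

{\it Step 2: the function $df/(f\,dh)$ has non zero real part on $\Gamma$.} Since $(Z+Z^{-1})^2=4(1+S^2)$, we can write \eqref{key} as
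$$\Big(\frac{df}{f\,dh}\Big)^2=4\Big(1-\frac\lambda f\Big)\,Z^2\,(1+S^2).$$
None of the factors vanishes. The imaginary part of $Z-Z^{-1}=2S$ shows that $|\sin\arg Z|\leqslant|S|$. By \eqref{b1} and \eqref{b2} the absolute values of the arguments of the three factors are at most
$$\arcsin0.98<79^\circ,\qquad2\arcsin0.6<74^\circ,\qquad\arcsin0.36<22^\circ .$$
Their sum is less than $180^\circ$. So the product does not belong to $(-\infty,0]$, as claimed.

{\it Step 3: conclusion.} The form $dh$ does not vanish on $\Gamma$, because $X$ is an immersion and $|\gamma|=1$ there. By step 2, $df\neq0$ on $\Gamma$. So the Gauss curvature is negative along $\Gamma$, and $f$ makes $\Gamma$ a four-sheeted covering of the circle of radius $\rho$.

The functions $\sqrt\mu$, $S$ and $\sqrt{1+S^2}$ are single valued on this circle. So are the two distinct roots $Z=S\pm\sqrt{1+S^2}$ and the corresponding values of $\lambda$. By \eqref{zw} and \eqref{b1} the same holds for $z=\pm i\mu\sqrt{1-\lambda/f}\neq0$, and then for $w$. Thus every lift of the circle closes after one turn, and $\Gamma$ has four components.

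We parametrize a component by $\gamma=e^{i\phi}$. Along it \eqref{weier} gives
$$d(X_1+iX_2)=\frac12\Big(\overline{dh/\gamma}-\gamma\,dh\Big)=-ie^{i\phi}\,\im dh=ie^{i\phi}\,\re\Big(\frac{f\,dh}{df}\Big)\,d\phi .$$
By step 2 the projection is a regular closed curve whose tangent turns monotonically, and exactly once. It is therefore simple and strictly convex.
\end{proof}

\noindent
Let $\Delta_j$ be the closed convex disk bounded by $\pi(\Gamma_j)$.

\begin{lemma}\label{fold}
Near a point $\xi\in\Gamma_j$, each of the two sides of $\Gamma_j$ is a graph over the outer side of $\partial\Delta_j$. At distance $s$ from $\pi(\xi)$ along the outer normal, the heights of these two graphs are $X_3(\xi)\pm\kappa\sqrt s+o(\sqrt s)$, for some $\kappa>0$.
\end{lemma}

\begin{proof}
Let $v$ be tangent to $\Gamma_j$ at $\xi$. By proposition \ref{convex}, $v$ and the vertical vector $e_3$ form a basis of the tangent plane. The third component of the normal vanishes along $\Gamma_j$, so the second fundamental form satisfies $II(v,e_3)=0$. Since the curvature is negative, $II(v,v)$ and $II(e_3,e_3)$ are non zero and have opposite signs.

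We write the surface as a graph over its vertical tangent plane. Since $II(e_3,e_3)\neq0$, the Morse lemma with a parameter shows that $\pi$ has a fold along $\Gamma_j$, and it gives the expansion of the heights. The sign of $II(e_3,e_3)$ determines the side of $\partial\Delta_j$ which is covered. The sign of $II(v,v)$ determines the side towards which $\partial\Delta_j$ bends. So the covered side is the outer one.
\end{proof}

\section{The embeddedness and the symmetries of the surface}\label{embedded}

\begin{lemma}\label{graphs}
The disks $\Delta_j$ are pairwise disjoint. The set $M\setminus\Gamma$ has three components $\Omega_0,\Omega_+,\Omega_-$, which contain the ends $P_0,P_+,P_-$ respectively. Each $\Gamma_j$ bounds $\Omega_0$ and exactly one of $\Omega_\pm$. Each component is a graph over the complement of the disks which correspond to its boundary curves.
\end{lemma}

\begin{proof}
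Let $\Omega$ be a component of $M\setminus\Gamma$. The map $\pi$ is a local diffeomorphism on $\Omega$ and it is proper on the closure of $\Omega$. For $\zeta$ outside the curves $\partial\Delta_j$, let $n(\zeta)$ be the number of preimages of $\zeta$ in $\Omega$. By lemma \ref{fold} the function
\begin{equation}\label{count}
n(\zeta)+\#\{j:\ \Gamma_j\subset\partial\Omega,\ \zeta\in\Delta_j\}
\end{equation}
extends to a locally constant function on the whole plane. Near infinity it is equal to the number of ends of $\Omega$. Since $\partial\Omega\neq\emptyset$, it follows that $\Omega$ has at least one end.

Suppose that $\Omega$ has exactly one end. Then \eqref{count} is equal to $1$. So the disks involved have disjoint interiors, and $\pi$ maps $\Omega$ bijectively onto the complement of their union. These disks cannot touch, since $\pi(\Omega)$ contains an outer collar of each of them.

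The set $\Omega_0=\{|f|<\rho\}$ contains only the end $P_0$. So it is connected and the previous paragraph applies to it. Its boundary is the whole of $\Gamma$, hence the four disks are disjoint. The closure of $\Omega_0$ in $\Sigma$ is a sphere with four holes, and its Euler characteristic is $-2=\chi(\Sigma)$. Therefore $\{|f|\geqslant\rho\}\subset\Sigma$ has Euler characteristic $0$. As it has four boundary curves, it is not connected. It contains two ends, so it has exactly two components, with one end each.
\end{proof}

\begin{proposition}\label{embedding}
The immersion $X$ is a proper embedding.
\end{proposition}

\begin{proof}
Let $u_0,u_+,u_-$ be the functions whose graphs are $\Omega_0,\Omega_+,\Omega_-$. Let $U$ be the complement of the four disks. It is a connected open set. The three differences
$$u_+-u_0,\qquad u_0-u_-,\qquad u_+-u_-$$
are continuous on $\overline U$ and tend to $+\infty$ at infinity. Let $m$ be the smallest value taken by any of them on $\overline U$. By the strong maximum principle for the difference of two minimal graphs, all of them are greater than $m$ in $U$.

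Let $\zeta\in\partial\Delta_j$, and suppose that $\Gamma_j$ bounds $\Omega_+$. The other case is analogous. At $\zeta$ we have $u_+=u_0$, and $u_-$ is smooth near $\zeta$. By lemma \ref{fold} one of the functions $u_+,u_0$ decreases with infinite slope along the outer normal. So the common value of $u_0-u_-$ and $u_+-u_-$ at $\zeta$ is greater than $m$.

Therefore $m$ is attained only at points of the curves $\partial\Delta_j$, by the difference of the two graphs which are joined along $\Gamma_j$. So $m=0$ and all the other differences are positive. This shows that the three points of $M$ over a point of $U$ have distinct heights, and that so do the two points over a point of $\partial U$. Over an interior point of a disk there is only one point of $M$. So the proper immersion $X$ is injective.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Propositions \ref{reduction}, \ref{solution} and \ref{embedding} give an embedded surface which satisfies (1).

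We normalize $X$ by $X(0,-1)=0$. The map $(z,w)\mapsto(-z,w)$ pulls each $\eta_j$ back to $-\eta_j$, so it induces the symmetry $X\mapsto-X$. The map $(z,w)\mapsto(-\bar z,\bar w)$ pulls each $\eta_j$ back to $-\bar\eta_j$, so it induces the reflection in the plane $X_2=0$. These two symmetries generate a group of order $4$. The first one shows that the planar end is asymptotic to the plane $X_3=0$.

Any symmetry of the surface preserves the planar end and its asymptotic plane. So it induces a conformal or anticonformal automorphism of $\Sigma$ which fixes $P_0$ and sends $X_3$ to $\pm X_3$. By lemma \ref{divisors} the function $h=\int_{P_0}dh$ is a local coordinate at $P_0$, and $X_3=\re h$. In this coordinate the automorphism is one of the four maps $h\mapsto\pm h$, $h\mapsto\pm\bar h$. This proves (2).

The axis of a catenoidal end is the vertical line such that $X_3=\alpha\log r+{\rm const}+O(r^{-2})$ when $r$ is the distance from it. By symmetry the axes of the ends $P_\pm$ pass through $(\pm\ell,0,0)$ for some real $\ell$. At the planar end $X_3=\nu X_1/r^2+O(r^{-2})$, and $\nu\neq0$ because $dh$ does not vanish at $P_0$. The vector field $X_1\nabla X_3-X_3\nabla X_1$ is divergence free on $M$. Its outward flux is $2\pi\ell$ through each catenoidal end and $-2\pi\nu$ through the planar end. (This is the usual balancing of torques, see \cite{HK}.) Hence $\ell=\nu/2\neq0$, which proves (3).
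\end{proof}

\section{Appendix}

\subsection{The reduction to Legendre's integrals}\label{legendre}
We prove \eqref{means}. Along $\alpha_1$ we put $x=x_0+N\tan^2(\phi/2)$, with $\phi\in\R/2\pi\mathbb Z$. Let $W=\sqrt{1-k^2\sin^2\phi}$. Since $C(x_0+t)=t(t^2+2pt+N^2)$, we have $dx/y=d\phi/(\sqrt N\,W)$. Moreover
$$\tan^2\frac\phi2\;\frac{d\phi}W=\Big(\frac1W-2W\Big)d\phi+2\,d\Big(W\tan\frac\phi2\Big).$$
The last term does not contribute to the integral along the indented curve. Hence $m_1=x_0+N(1-2E/K)$.

Along $\alpha_2$ we put $x=x_0-N\tan^2(\phi/2)$. Since $-C(x_0-t)=t(t^2-2pt+N^2)$, the same computation applies with $1-k^2$ in place of $k^2$. It gives $m_2=x_0-N(1-2E'/K')$ and $J=2K'/\sqrt N$.

\subsection{The identities satisfied by the Gauss map}\label{identities}
We prove \eqref{quadratic}, \eqref{zw} and \eqref{key}. We put $u=z^2$, $l=a+bu$, $n=f-1$ and
$$\omega=\frac{ul}{A+w}=\frac{A-w}l .$$
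The definition of $f$ gives $f=(u+\omega)/A$, that is $\omega=f+nu$. The definition of $\lambda$ is $f\lambda=f^2+n^2u$. These two relations give $u=-\mu^2(1-\lambda/f)$ and $\omega=\mu(\lambda-1)$. Since $w=A-l\omega$, this proves \eqref{zw}.

Adding $A+w=ul/\omega$ and $A-w=l\omega$ we get $l(u+\omega^2)=2A\omega$. Since $f-n=1$, we also have $u+\omega^2=A(f^2+n^2u)$. Therefore $lf\lambda=2\omega$, that is
$$F(u,f):=(a+bu)(f^2+n^2u)-2(f+nu)=0 .$$
If we substitute $u=f(\lambda-f)/n^2$, this equation becomes
$$bf\lambda^2+(an^2-bf^2-2n)\lambda+2n=0 .$$
This is \eqref{quadratic}, because $an^2-bf^2-2n=fD$.

On $\Sigma$ the partial derivatives of $F$ are
$$F_f=2(l\omega-A)=-2w,\qquad F_u=bf\lambda+ln^2-2n=-\frac{\beta f\lambda^2+2n}\lambda .$$
So $dz/w=df/(zF_u)$. Moreover $(A+w)/u=l/\omega=2/(f\lambda)$, and hence
$$\eta_0=f\eta_1=\frac2\lambda\,\frac{dz}w=-\frac{2\,df}{z(\beta f\lambda^2+2n)} .$$
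It follows that
$$\frac{df}{f\,dh}=\frac{iz}\mu\Big(1+\frac{\beta\mu\lambda^2}2\Big).$$
Taking the square and using \eqref{zw} we obtain \eqref{key}.

\end{document}
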